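\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\BF}{\mathbb F}
\newcommand{\BA}{\mathbb A}\newcommand{\Cb}{\mathbb C_p^\flat}
\newcommand{\CO}{\mathcal O}\newcommand{\CE}{\mathcal E}\newcommand{\CW}{\mathcal W}
\newcommand{\CZ}{\mathcal Z}\newcommand{\CH}{\mathcal H}\newcommand{\CC}{\mathcal C}
\newcommand{\CX}{\mathcal X}\newcommand{\CL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fm}{\mathfrak m}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\nd}{\mathrm{nd}}\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Ainf}{\mathbf A_{\mathrm{inf}}}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Norm}{Norm}\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
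\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Properness of the adic Hilbert eigenvariety]{Properness of the Adic Hilbert Eigenvariety\\ and Constancy of Fredholm Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the cuspidal Hilbert eigenvariety for a totally real field $F$ and a prime $p$. We show that, after any base change on the weight space, every factor of the characteristic series of $U_p$ has locally constant degree. The case of degree one is properness in the sense of Buzzard--Calegari, which therefore holds for all $F$ and $p$, without Zhu's hypothesis on Sen polynomials. The case of infinite degree shows that every irreducible component of the eigenvariety surjects onto a component of the weight space. For odd $p$ the theorem extends to the characteristic $p$ boundary, where it holds exactly at the weights whose components at the primes above $p$ all have infinite order.
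\end{abstract}

\keywords{Hilbert eigenvarieties, properness, Fredholm series, pseudorigid spaces}
\subjclass[2020]{Primary 11F33; Secondary 11F41, 11F80, 14G22}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}
Coleman and Mazur \cite{CM} asked whether a family of finite slope eigenforms over a punctured disc can acquire infinite slope at the puncture. Following Buzzard and Calegari \cite{BuCa}, an eigenvariety is called \emph{proper} if this never happens. After the partial results of \cite{BuCa,Cal}, Diao and Liu \cite{DL} proved that the eigencurve is proper, and Ye \cite{Ye} gave a second proof. Bellovin \cite{Bel24} carried the method of Diao--Liu to the characteristic $p$ boundary of the weight space. For the cuspidal Hilbert eigenvariety of Andreatta--Iovita--Pilloni \cite{AIP}, Hattori \cite{Hat} treated certain integral weights. Zhu \cite{Zhu} recently proved properness under a non-vanishing hypothesis on Sen polynomials, and unconditionally when $F$ has a single prime above $p$.

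Properness only controls families with finitely many sheets over a punctured disc, whereas a component of an eigenvariety can have infinitely many. The image of a component in the weight space is Zariski open. Properness does not exclude that all of its sheets tend to infinite slope over some weight, with no finite set of them forming a family over a punctured disc. We prove a statement which excludes this as well, and we determine where on the boundary it holds.

\subsection{Main result}
Let $F$ be a totally real field of degree $g$, let $N\geq4$ be prime to $p$, and let $E/\BQ_p$ be a finite extension splitting $F$, with ring of integers $\CO$. Put $\Lambda=\CO[[(\CO_F\otimes\BZ_p)^\times\times\BZ_p^\times]]$. Let $\CE\to\CW$ be the cuspidal Hilbert eigenvariety of tame level $N$, normalized as in \cite{Zhu}. In \cite{AIPad} it is extended to an adic eigenvariety $\CE^\ad\to\CW^\ad$ over the analytic locus of $\Spa\Lambda$, from which it is recovered by inverting $p$.

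For a weight $(\nu,w)$ put $\kappa=\nu^2\cdot(w\circ\Norm_{F/\BQ})$, and let $\kappa_\fp$ be its restriction to $\CO_{F_\fp}^\times$. Call a point of $\CW^\ad$ \emph{degenerate} if it has characteristic $p$ and $\kappa_\fp$ has finite order for some $\fp\mid p$. The other points form a Zariski open subspace $\CW^\nd\supset\CW$.

Let $P\in\Lambda[[T]]$ be the characteristic series of $U_p$. Given a pseudorigid space $Y$ over $\CW^\ad$, for instance a rigid space over $\CW$, a \emph{factor of $P$ over $Y$} is a Fredholm series $\Phi$ on $Y$ such that $\Phi_y$ divides $P_y$ at every maximal point $y$.

\begin{theorem}\label{thm:main}
Let $Y$ be a connected pseudorigid space with a morphism $Y\to\CW^\nd$. If $p=2$, assume that $p$ is invertible on $Y$.
\begin{enumerate}
\item If $Y$ is normal and $S\subset Y$ is Zariski closed and nowhere dense, every morphism $Y\setminus S\to\CE^\ad$ over $\CW^\ad$ extends to $Y$.
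\item For every factor $\Phi$ of $P$ over $Y$, the degree $\deg\Phi_y\in\BZ_{\geq0}\cup\{\infty\}$ is independent of the maximal point $y$.
\end{enumerate}
In particular, $\CE\to\CW$ is proper for every $F$ and every $p$.
\end{theorem}

Part (1) will be deduced from the case of (2) in which $\Phi$ is linear. The general case gives the following.

\begin{corollary}\label{cor:comp}
Every irreducible component of $\CE$ surjects onto a connected component $\CW_1$ of $\CW$. Either it is finite over $\CW_1$, or it has infinitely many points above every weight in $\CW_1$. If $p$ is odd, the first case occurs only for ordinary components, and the closure of the component in $\CE^\ad$ has a point above every non-degenerate weight in the closure of $\CW_1$.
\end{corollary}

The set $\CW^\nd$ cannot be enlarged.

\begin{theorem}\label{thm:sharp}
Let $w_0$ be a degenerate maximal point of $\CW^\ad$. There are a connected normal curve $Y\to\CW^\ad$ and a point $0\in Y$ above $w_0$, with $p$ invertible on $Y\setminus\{0\}$, for which Theorem~\ref{thm:main}(2) fails. If $N$ is divisible by a certain integer prime to $p$, depending only on $F$ and $p$, then $Y$ can be chosen so that (1) also fails, with $S=\{0\}$.
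\end{theorem}

\begin{remark}
Zhu's main theorem \cite[Theorem~8.1]{Zhu} is Theorem~\ref{thm:main}(1) for a disc in characteristic zero, under the hypotheses recalled above. Bellovin proves her boundary result for the eigencurve in an axiomatic setting which also covers certain unitary and Hilbert eigenvarieties, so it overlaps with part (1). Here $Y$ is arbitrary, possibly of pure characteristic $p$, and the condition on the weight is sharp. For $F=\BQ$, Hattori and Newton \cite{HN} deduced from \cite{DL} that components of finite degree are finite over the weight space. They also showed, using an argument of Chenevier, that the halo conjecture forces such components to be ordinary.

We do not prove Theorem~\ref{thm:main} on the boundary when $p=2$, because the finiteness theorem that we quote from \cite{Bel24} is stated for odd $p$.
\end{remark}

\subsection{Ideas of the proof}
The essential case is a factor $\Phi\neq1$ over a curve, with $\Phi\equiv1$ modulo a local parameter $x$. Let $\Theta(M)$ be the supremum of $v(x)$ over the zeros of $\Phi$ of slope at most $M$. An estimate of the type used by Wan \cite{Wan} bounds $\Theta$ by a polynomial. We show that $\Theta$ grows faster than any polynomial.

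As in \cite{DL,Zhu}, the arithmetic input is a period $e$ of the Galois representation at $\fp$, on which Frobenius acts by the $U_\fp$-eigenvalue. Instead of comparing $e$ with de Rham periods, we expand it at a Gauss point of irrational radius. The Frobenius equation concentrates the expansion in degrees proportional to the slope. We then construct an analytic complement $e''$ with $e\wedge e''=1$ whose size is almost inverse to that of $e$. This is a problem about the determinant alone, and it is where non-degeneracy enters.

Pairing a coefficient of $e$ with a coefficient of $e''$ gives a function which is nearly maximal at a chosen point of slope at most $M$, and exponentially small where the slope is a suitable bounded multiple of $M$. The maximum principle then yields $\Theta(CM)\gg\Theta(M)M/\log M$. No constant depends on the Galois representation, which is why infinitely many sheets cause no difficulty.

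\subsection{Structure of the paper}
Section~\ref{sec:periods} introduces the period rings. Sections~\ref{sec:inverse} and~\ref{sec:cutoff} contain the local argument, and Section~\ref{sec:eigen} the global input. Theorem~\ref{thm:main} and Corollary~\ref{cor:comp} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. The appendices contain two elementary lemmas.

\medskip
\noindent\textbf{Notation and conventions.}
For pseudorigid spaces over $\CO$ see \cite{JN,Lou}. Pseudoaffinoid algebras are excellent and Jacobson. A \emph{point} is always a maximal point; its residue field $k(y)$ is a local field. A \emph{curve} is a normal pseudorigid space of pure dimension one. Every point of an irreducible pseudoaffinoid space of positive dimension is in the image of a connected curve which does not map into a given proper Zariski closed subset. \emph{Riemann extension} means the theorem that $\CO^+(Y)=\CO^+(Y\setminus S)$ for $Y$ normal and $S$ Zariski closed and nowhere dense \cite[Theorem~1]{Lou}.

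Let $A$ be a reduced pseudoaffinoid algebra with a chosen pseudo-uniformizer $u$, which is also used for all $A$-algebras. We normalize the valuation $v_y$ of $k(y)$ by $v_y(u)=1$ and put $v=\inf_yv_y$. The infimum is attained, $v$ defines the topology, and $v$ is the minimum of finitely many valuations supported at minimal primes. If $x$ generates a maximal ideal of a domain $A$, then by the open mapping theorem, division by $x$ and lifting from $A/x$ lower $v$ by a bounded amount. The \emph{slope} of a zero $z$ of a Fredholm series in $T$ is $-v_z(T)$.

\section{Families of \texorpdfstring{$p$}{p}-adic representations}\label{sec:periods}

In Sections~\ref{sec:periods}--\ref{sec:cutoff}, $K$ is a finite extension of $\BQ_p$ such that $K(\mu_{p^\infty})/K$ is a totally ramified $\BZ_p$-extension. We write $\Gamma=G_K/H_K$ for its group and fix a generator $\gamma$. The residue field $\BF$ of $K$ is identified with that of $\CO$, and $q=|\BF|$. If $p=2$, we only consider algebras in which $p$ is invertible.

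\subsection{Period rings}
Let $v^\flat$ be the usual valuation of $\Cb$. Fix a pseudo-uniformizer $\varpi$ and lifts $x_i\in\CO_{\Cb}$ of an $\BF$-basis of $\CO_{\Cb}/\varpi$. The $[x_i]$ form a topological basis of $\Ainf=W(\CO_{\Cb})$ over $W(\BF)[[\,[\varpi]\,]]$. Put $\beta_{i,m}=[x_i][\varpi]^m$ for $m\in\BZ$. For real $r>0$ and $A$ as above, let $B_A^r$ be the completion of $A\otimes_{W(\BF)}\Ainf[1/[\varpi]]$ for
\[
\val_r\Bigl(\sum a_{i,m}\beta_{i,m}\Bigr)=\min_{i,m}\bigl(v(a_{i,m})+mr\,v^\flat(\varpi)\bigr).
\]
It is a Banach $A$-algebra with orthogonal basis $(\beta_{i,m})$. Other choices of $\varpi$ and $x_i$ change $\val_r$ by a bounded amount. The group $G_K$ acts by $A$-linear isometries, and the $q$-power Frobenius is an $A$-linear isomorphism $\varphi_q\colon B^{qr}_A\to B^r_A$ with
\begin{equation}\label{eq:frob}
|\val_r(\varphi_qb)-\val_{qr}(b)|\leq C.
\end{equation}
Here and below, constants $C$ are independent of $A$. Let $B_A$ be the ring of series which converge for every $r$.

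If $A=L$ is a local field with uniformizer $\pi$, then $B_L^r$ is a finite product, indexed by the $\BF$-embeddings of the residue field of $L$ into $\overline\BF$, and $G_K$ permutes the factors transitively. Each factor is the completion of the ring of sums $\sum[a_l]\pi^l$ for the Gauss valuation $\min_l(lv(\pi)+rv^\flat(a_l))$, which is multiplicative \cite[\S1.4]{FF} and differs from $\val_r$ by at most $rv^\flat(\varpi)$.

From now on $r$ is a fixed \emph{irrational} number and $\val=\val_r$. Every non-zero sum then has a single dominant term, so each factor is a field.

\begin{lemma}\label{lem:small}
Let $V$ be a two-dimensional representation of $G_K$ over a local field $L$. Use a basis of a stable lattice to define $\val$ and the determinant pairing $[\ ,\ ]$ on $V\otimes B^r_L$. For every non-zero invariant $e\in V\otimes B_L^r$ there is an $e'$ with $[e,e']=1$ and $\val(e')\geq-\val(e)-C$.
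\end{lemma}

\begin{proof}
By invariance, $e=(e_1,e_2)$ has the same Gauss valuation in all factors. In each factor take $e'=(0,1/e_1)$ or $e'=(-1/e_2,0)$, inverting the larger coordinate.
\end{proof}

\subsection{Periods in families}
Let $V$ be a finite projective $A$-module with a continuous action of $G_K$. We use the following results, from \cite{BC,KPX} if $p\in A^\times$ and from \cite[Theorem~1.1]{Bel23} and \cite[Theorem~1.1 and \S3]{Bel24} otherwise.
\begin{itemize}
\item There is a projective $(\varphi,\Gamma)$-module $D(V)$ on a half-open annulus over $A$, with coordinate $\pi_K$. Its formation is exact and commutes with specialization, and it becomes equivariantly isomorphic to $V$ over the perfect Robba ring.
\item The Herr complex of a projective $(\varphi,\Gamma)$-module is perfect of amplitude $[0,2]$ over $A$ and commutes with specialization.
\end{itemize}
We always take the component of $D(V)$ corresponding to the given map $W(\BF)\to A$. Over a field, we say that $V$ \emph{has an $\alpha$-period} if $D(V)^{\varphi_q=\alpha,\Gamma=1}\neq0$.

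\begin{proposition}\label{prop:periods}
Let $\Spa A$ be a connected curve, let $V$ have rank two, and let $\alpha\in A^\times$. Suppose that $V_y$ has an $\alpha(y)$-period for infinitely many $y$. Then it has one for every $y$, and there is an invertible $A$-module
\[
\CL\subset(V\otimes_AB_A)^{G_K=1,\ \varphi_q=\alpha}
\]
whose local generators are non-zero at every point. They are unimodular in $V\otimes B^r$ in each of the following cases:
\begin{enumerate}
\item $p=0$ in $A$;
\item $u=p$;
\item $p\in A^\times$, and for some $y$ no Sen weight of $V_y$ is a non-zero integer.
\end{enumerate}
\end{proposition}

\begin{proof}
The module $D(V)^{\varphi_q=\alpha,\Gamma=1}$ is $H^0$ of the twist of $D(V)$ by the unramified rank one object with $\varphi_q=\alpha^{-1}$ \cite[Lemma~6.2.3]{KPX}. It is therefore the kernel of a map of finite projective $A$-modules, compatibly with specialization. By hypothesis this map is not generically injective. Since $A$ is Dedekind, the kernel contains a rank one direct summand $\CL$ of the source. This proves the first assertion. The comparison isomorphism maps $\CL$ to $V\otimes B^{r'}_A$ for all small $r'$, injectively on each fibre. The equation $\varphi_qe=\alpha e$ then gives convergence for all $r'$.

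For unimodularity, suppose $\CL=Ae$; the general case is the same. By Frobenius we may replace $r$ by $r/q^l$ with $l$ large. Choose a closed relative annulus on which $D(V)$ is defined and whose ring $\mathcal R$ maps to $B^r_A$. Let $J\subset\mathcal R$ be the ideal generated by the values of linear forms on $e$. It is stable under $\Gamma$ and non-zero in each fibre. We need $JB_A^r=B_A^r$.

In case (1), a zero of $J$ in a fibre has a finite $\Gamma$-orbit. It is thus a zero of $\gamma^l(\pi_K)-\pi_K$ for some $l\geq1$. This is a non-zero element of $\BF[[\pi_K]]$, so it has no zero with $0<|\pi_K|<1$. Hence $J=\mathcal R$. (The absence of zeros in characteristic $p$ is also observed in \cite{Bel24}.)

If $p\in A^\times$, then by \cite[\S6.2]{KPX} the module generated by $e_y$ is $\prod_\tau\mathbf t_\tau^{n_\tau}$ times its saturation, where the $\mathbf t_\tau$ are the factors of Fontaine's element $\mathbf t$. So $J$ contains a power of $\mathbf t$. In case (2) we are done, since $\mathbf t$ is a non-zero element of the field $B^r_{W(\BF)[1/p]}$.

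In case (3), $\mathcal R/J$ is a finite $A$-module. At a point of its support some $n_\tau$ is positive, so the saturation has a non-zero integral Sen weight. Thus the support is not everything, and $J$ contains a non-zero element of $A$. On the other hand $J+\fm_y$ generates $B_A^r$ for every $y$, by Lemma~\ref{lem:small}. Hence $J$ does too.
\end{proof}

\subsection{The Tate--Sen decomposition}\label{sec:TS}
Suppose that $u=p$, and put $K_0=W(\BF)[1/p]$. The field $B=B^r_{K_0}$ is the completion of Colmez's ring $\widetilde{\mathbf A}^{(0,r]}[1/p]$ for the Gauss valuation at $r$. The Tate--Sen conditions for this ring (\cite[\S\S8--10]{Col}; see also \cite[Proposition~4.2.1]{BC}) are bounds for that valuation, so they pass to the completion. They give the following, where $X=\varphi^{-l}(\pi_K)$ for a fixed large $l$.
\begin{itemize}
\item[(T1)] The continuous cohomology group $H^1(H_K,B)$ vanishes.
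\item[(T2)] The closure $\CH$ of $K_0[X^{\pm1}]$ is a $\Gamma$-stable field with orthogonal basis $(X^m)_{m\in\BZ}$. We have $B^{H_K}=\CH\oplus\CX$ for a closed $\Gamma$-stable $\CH$-subspace $\CX$ on which $\gamma-1$ is bijective.
\end{itemize}
When $u=p$ we take $\varpi$ to be the reduction of $X$ modulo $p$. As $l\to\infty$, the Gauss valuation of $X/[\varpi]-1$ is at least $1-o(1)$ and $v^\flat(\varpi)\to0$. So we may assume that $\val(X/[\varpi]-1)>0$.

For $n\geq1$, let $\CC_{n,A}$ be the closure of $A[X^{\pm p^n}]$ in $B_A^r$. By the last inequality, the $\beta_{i,m}$ with $0\leq m<p^n$ form an orthogonal basis of $B_A^r$ over $\CC_{n,A}$.

\section{A left inverse for the Galois coboundary}\label{sec:inverse}

\subsection{The setup and goal}\label{sec:setup}
Let $Y=\Spa R$ be a connected curve and $0\in Y$ a point whose ideal is generated by $x$. Write $R_t$ for the ring of $\{v(x)\geq t\}$ and $L=k(0)$. Let $\delta\colon G_K\to R^\times$ be a continuous character, with specialization $\delta_0$ at $0$. Assume one of the following:
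\begin{itemize}
\item $L=\BF((u))$, and $\delta_0$ has infinite image on the inertia group $I_K$;
\item $L=E$ and $u=p$.
\end{itemize}
For an $R$-algebra $A$, define a map to the space of continuous functions on $G_K$ by
\[
d\colon B_A^r\to C(G_K,B_A^r),\qquad (d\lambda)(\sigma)=\delta(\sigma)^{-1}\sigma(\lambda)-\lambda.
\]
Both sides have orthogonal bases independent of $A$. So a bounded linear operator between them extends to any base change, with the same bound. Constants may now depend on $R$, $x$ and $\delta$, but not on the integer $n$ below.

\begin{proposition}\label{prop:Q}
For every large $n$ there is an $R_{4n}$-linear map $Q\colon C(G_K,B^r_{R_{4n}})\to B^r_{R_{4n}}$ with $\val(Qb)\geq\val(b)-4n$, such that one of the following holds.
\begin{enumerate}
\item[(a)] $Qd=1$.
\item[(b)] $L=E$, and there is a unit $s\in B^r_{R_{4n}}$ with $\val(s)+\val(s^{-1})\geq-C$ such that $\lambda-Qd\lambda\in s\,\CC_{n,R_{4n}}$ for all $\lambda$.
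\end{enumerate}
\end{proposition}

\subsection{Characteristic \texorpdfstring{$p$}{p}}

\begin{lemma}\label{lem:gap}
If $L=\BF((u))$, then $\val(d\lambda)\leq\val(\lambda)+C$ for all $\lambda\in B^r_L$.
\end{lemma}

\begin{proof}
Suppose not. Then there are non-zero $\lambda_j$ in the field $B_L^r$ with $\sigma(\lambda_j)/\lambda_j\to\delta_0(\sigma)$ uniformly on $I_K$. Since $\delta_0(I_K)$ is infinite, there is a largest $a$ such that it lies in $L'=\BF((u^{p^a}))$. Decompose $B^r_L=\bigoplus_{0\leq i<p^a}u^iB^r_{L'}$ and keep a dominant component of each $\lambda_j$. Replacing $L$ by $L'$, we may assume that $\delta_0(I_K)\not\subset L^p$.

Elements of $B_L^r$ are Laurent series in $u$ over $\Cb$. The derivation $\partial=u\,d/du$ commutes with $I_K$ and does not lower the Gauss valuation. So the $\omega_j=\partial\lambda_j/\lambda_j$ are bounded, and $\sigma\omega_j-\omega_j\to\partial\delta_0(\sigma)/\delta_0(\sigma)$ uniformly. The limit is a non-zero homomorphism on $I_K$. Taking a suitable coefficient, we get a bounded sequence $a_j\in\Cb$ and a non-zero continuous homomorphism $\epsilon\colon I_K\to\BF$ with
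\[
\sigma a_j-a_j\longrightarrow\epsilon(\sigma)\quad\text{uniformly on }I_K.
\]

Let $K'$ be the fixed field of $\ker\epsilon$. It has value group $\frac1{e'}\BZ$ for some $e'$. Suppose that $b\in\Cb$ is non-zero and $v^\flat(\sigma b/b-1)\geq C_0p^l$ on $\ker\epsilon$, with $C_0$ a large constant. Then $c=(b^{1/p^l})^\sharp$ satisfies $\sigma c/c\equiv1\pmod{p^3}$. By Ax's theorem \cite{Ax} there is $c'\in K'$ with
\[
v_p(c-c')\geq v_p(c)+3-p/(p-1)^2>v_p(c).
\]
Hence $v^\flat(b)\in\frac{p^l}{e'}\BZ$.

If $v^\flat(a_j)<0$ for infinitely many $j$, this applies to those $a_j$ with $l\to\infty$ and contradicts boundedness. So $a_j$ is integral for large $j$. Inertia acts trivially on the residue field of $\Cb$, so $\epsilon=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Q}}
Suppose first that $\val(d\lambda)\leq\val(\lambda)+3n$ for all $\lambda\in B^r_L$. By Lemma~\ref{lem:gap} this holds for large $n$ if $L$ has characteristic $p$. Since $L$ is discretely valued, $d$ has a left inverse over $L$ lowering $\val$ by at most $3n+C$. Lift its matrix entries to $R$, obtaining an operator $Q_1$. Then $Q_1d-1$ is $x$ times an operator lowering $\val$ by at most $3n+C$. So $Q_1d$ is an isometric automorphism over $R_{4n}$, and $Q=(Q_1d)^{-1}Q_1$ satisfies (a).

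Otherwise $L=E$, and there is $s\in B_L^r$ with $\val(ds)>\val(s)+3n$. We work over $R_{4n}$ and omit it from the notation. The cocycle $c_\sigma=\delta(\sigma)^{-1}\sigma(s)/s$ satisfies $\val(c_\sigma-1)\geq3n-C$. Conjugation by $s$ turns $d$ into the map $d_c$ given by $(d_c\lambda)(\sigma)=c_\sigma\sigma(\lambda)-\lambda$.

\emph{Step 1: normalizing $s$.} By (T1), the coboundary $B\to C(H_K,B)$ has closed image. So there is a bounded linear operator $Q_H$ which sends each cocycle to a primitive. Replacing $s$ by $s\exp(-Q_H\log c)$, we may assume that $c$ is trivial on $H_K$, hence has values in $B^{H_K}$. By (T2), $\log c_\gamma\in\CH+(\gamma-1)\mu$ for some $\mu\in\CX$ with $\val(\mu)\geq3n-C$. Replacing $s$ by $s\exp(-\mu)$, we may assume that $c$ has values in $\CH$. We still have $\val(c_\sigma-1)\geq3n-C$. For large $n$, the operator $\tilde\gamma-1$, where $\tilde\gamma=c_\gamma\gamma$, is therefore invertible on $\CX$, with inverse bounded independently of $n$.

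\emph{Step 2: a connection on $\CH$.} Fix $j$ such that $\gamma^{p^j}-1$ raises $\val$ by at least $2$ on $\CH$. Then $\log\gamma^{p^j}$ is a non-zero continuous derivation defined over $K_0$. So it equals $a\theta$, where $\theta=X\,d/dX$ and $a$ is a unit. By the Leibniz rule,
\[
\nabla:=a^{-1}\log\tilde\gamma^{p^j}=\theta+\eta,\qquad\val(\eta)\geq3n-C.
\]
Moreover $\nabla$ is a uniformly bounded operator composed with $\tilde\gamma-1$.

We now imitate the construction of Frobenius antecedents \cite{CD}. Write $\CH=\CC_n\oplus\CH'$, where $\CH'$ is the closed span of the $X^m$ with $p^n\nmid m$. On $\CH'$ the operator $\theta$ has an inverse lowering $\val$ by at most $n$. Hence $\eta=\eta_0+\theta\mu'$ with $\eta_0\in\CC_n$, $\val(\eta_0)\geq3n-C$ and $\val(\mu')\geq2n-C$. Put $s'=\exp(-\mu')$. Then $\nabla(s'\lambda)=s'(\theta+\eta_0)\lambda$. So $\nabla$ preserves $s'\CC_n$ and $s'\CH'$, and on the latter it has an inverse lowering $\val$ by at most $n$.

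\emph{Step 3: the operator.} Given $\lambda$, put
\begin{align*}
\lambda_1&=\lambda-Q_H(d_c\lambda|_{H_K})\in B^{H_K},\\
\lambda_2&=\lambda_1-(\tilde\gamma-1)^{-1}\mathrm{pr}_{\CX}(\tilde\gamma-1)\lambda_1\in\CH,\\
\lambda_3&=\lambda_2-\nabla^{-1}\mathrm{pr}_{s'\CH'}\nabla\lambda_2\in s'\CC_n.
\end{align*}
Inductively, each subtracted term, and hence each $d_c\lambda_i$, is a bounded linear function of $d_c\lambda$. Inserting fixed bounded projections onto $B^{H_K}$ and $\CH$ extends these functions to all cochains. Their sum lowers $\val$ by at most $n+C$. Conjugating back by $s$ gives (b), with the unit $ss'$. \qed

\section{Cut-off functions}\label{sec:cutoff}

Keep the setting of Section~\ref{sec:setup}. Put $\rho=rv^\flat(\varpi)$, and for $h\geq0$ let
\[
I(h)=\Bigl[\frac{h}{2(q-1)\rho},\ \frac{3h}{\rho}\Bigr].
\]

\begin{proposition}\label{prop:cutoff}
The following holds for all large $n$. Let $\Spa A$ be a connected curve over $\Spa R_{4n}$. Let $V,\alpha,\CL$ be as in Proposition~\ref{prop:periods}, with $\det V=\delta$, $v(\alpha)\geq0$ and $\CL$ unimodular. For every point $y_0$ there are $f\in A$ with $f(y_0)\neq0$ and integers $m_1,m_2$ such that, for every point $y$:
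\begin{enumerate}
\item $v_y(f)-v_{y_0}(f)\geq-5n$;
\item if $h=v_y(\alpha)$ and $I(h)\subset[0,p^n)\setminus\{m_1,m_2\}$, then $v_y(f)-v_{y_0}(f)\geq h/2-5n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $Q$ from Proposition~\ref{prop:Q}. In case (a) put $\CC=A$ and $s=1$, and let $j$ run over all pairs $(i,m)$. In case (b) put $\CC=\CC_{n,A}$, and let $j$ run over the pairs with $0\leq m<p^n$. In both cases $(\beta_j)$ is an orthogonal basis of $B_A^r$ over $\CC$. Let $\ell_j$ be the coordinate functionals.

\emph{Construction.} Locally on $\Spa A$, choose a generator $e$ of $\CL$, a perfect alternating pairing $[\ ,\ ]$ on $V$, and $e'\in V\otimes B^r$ with $[e,e']=1$. Since $[e,\sigma e']=\delta(\sigma)$, there is a cochain $b$ with
\[
\delta(\sigma)^{-1}\sigma e'-e'=b(\sigma)e,\qquad b(\sigma)=\delta(\sigma)^{-1}[\sigma e',e'].
\]
Put $e''=s^{-1}(e'-Q(b)e)$, and define elements of $\CC$ by
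\[
f_{jj'}=\begin{cases}[\ell_je,\ell_{j'}e'']&\text{in case (a)},\\
[\ell_je,\ell_{j'}e'']+[\ell_{j'}e,\ell_je'']&\text{in case (b)}.\end{cases}
\]
Replacing $e'$ by $e'+\lambda e$ adds $d\lambda$ to $b$, and so adds $s^{-1}(\lambda-Qd\lambda)e$ to $e''$. In case (a) this is zero. In case (b) it lies in $\CC e$, and it does not affect $f_{jj'}$ because the pairing is alternating. Rescaling $e$ or the pairing by a unit of $A$ rescales $e''$ by the inverse unit. So the $f_{jj'}$ are independent of all choices. They glue over $\Spa A$ and commute with specialization.

\emph{Estimates at a point $y$.} By this independence, we may compute $f_{jj'}(y)$ using a stable lattice in $V_y$ and the vector $e'$ of Lemma~\ref{lem:small}. Put $W=\val(e)$. Then $\val(b)\geq-2W-C$, so $\val(e'')\geq-W-\val(s)-4n-C$. With $\mu_{jj'}=\val(\beta_j)+\val(\beta_{j'})+\val(s)$, where $\val(s)$ is computed over $R_{4n}$, we get
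\begin{equation}\label{eq:bound}
\val(f_{jj'}(y))+\mu_{jj'}\geq-4n-C.
\end{equation}
Write $e=\sum e_{i,m}\beta_{i,m}$ with $e_{i,m}\in V_y$. By \eqref{eq:frob} and $\varphi_qe=\alpha e$, we have $\val_{qr}(e)\geq W+h-C$ and $\val_{r/q}(e)\geq W-h-C$. Therefore
\[
v_y(e_{i,m})+m\rho-W\geq\max\bigl\{h-(q-1)m\rho,\ (1-q^{-1})m\rho-h\bigr\}-C.
\]
The right side is at least $h/2-C$ for $m\notin I(h)$. Let $m_1,m_2$ be the second entries of $j,j'$. Under the hypothesis of (2), $\ell_j$ and $\ell_{j'}$ kill all terms of $e$ with $m\in I(h)$. So \eqref{eq:bound} improves by $h/2$.

\emph{Choice of $f$.} The sum $\sum f_{jj'}\beta_j\beta_{j'}$ equals $1$ in case (a) and $2/s$ in case (b). Hence $\val(f_{jj'}(y_0))+\mu_{jj'}\leq C$ for some $j,j'$. In case (a) take $f=f_{jj'}$. In case (b) expand $f_{jj'}$ in powers of $X^{p^n}$, and let $f$ be the coefficient of a term which is dominant at $y_0$. Comparing with \eqref{eq:bound} and its improvement gives (1) and (2) for large $n$.
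\end{proof}

\section{The adic cuspidal Hilbert eigenvariety}\label{sec:eigen}

From \cite{AIPad} we use only that $P$ is a Fredholm series with coefficients in $\Lambda$, and that $\CE^\ad$ is finite over $\CZ^\ad=V(P)\subset\CW^\ad\times\BA^1$, extending the finite surjection from $\CE$ to its spectral variety $\CZ$. On $\CZ^\ad$ the function $U_p=T^{-1}$ is a unit bounded by $1$.

\subsection{Growth of the characteristic series}

\begin{lemma}\label{lem:growth}
Let $Y=\Spa R\to\CW^\ad$ with $R$ reduced, and let $\Phi=\sum c_lT^l$ be a factor of $P$ over $Y$. There are constants $C,a$ such that $v(c_l)-lM\geq-CM^a$ for all $l$ and all $M\geq1$.
\end{lemma}

\begin{proof}
After enlarging $E$, each component of $\CW$ is the open polydisc attached to $\CO[[T_0,\dots,T_g]]$. Let $U$ be the closed polydisc whose radius is the absolute value of a uniformizer of $E$. By \cite[\S\S5--6]{Zhu}, $P|_U$ is the characteristic series of $U_p$ on a finite sum of Banach modules with property (Pr). Each is a direct summand of a finite module over $\CO(X_v\times U)$, where $X_v$ is an affinoid strict neighbourhood of the ordinary locus in a minimal compactification. The operator $U_p$ factors through restriction to the relatively compact subdomain $X_{v/p}$.

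Choose affinoid generators $z_1,\dots,z_b$ of $\CO(X_v)$ of norm less than $1$ on $X_{v/p}$. Each of our modules is a quotient of a finite free $\CO(U)\langle z_1,\dots,z_b\rangle$-module, and (Pr) provides a continuous $\CO(U)$-linear section. The resulting lift of $U_p$ has the same characteristic series. It sends monomials of degree $i$ to elements of valuation at least $\varepsilon i-C$, for some $\varepsilon>0$. There are $O(i^b)$ monomials of degree at most $i$. Expanding minors, and decreasing $\varepsilon$, we find that the $l$-th coefficient of $P$ has valuation at least $\varepsilon l^{1+\varepsilon}-Cl$ on $U$.

The supremum valuation on $U$ is a constant multiple of the order function for the maximal ideal of $\CO[[T_0,\dots,T_g]]$. The generators of this ideal have valuation bounded below by a positive constant on $Y$. So a bound of the same shape holds uniformly at the points of $Y$, which proves the lemma for $P$.

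At a point $y$, the Gauss valuation $\min_l(v_y(c_l)-lM)$ is additive in products, and it is at most $0$ on $P_y/\Phi_y$. So the bound passes to $\Phi$.
\end{proof}

\subsection{Galois representations}
We recall the following from \cite[Propositions~6.4, 6.9, 7.4 and Theorems~7.2, 7.3]{Zhu}. The space $\CE$ is reduced, classical points are Zariski dense in it, and it carries a continuous two-dimensional pseudo-character $\tr$ of $G_F$ bounded by $1$. Let $\rho_z$ be the semisimple representation at $z$. For $\fp\mid p$, view $\nu_\fp$ as a character of $G_{F_\fp}$ by means of the uniformizer $x_\fp$ used to define $U_\fp$. There is a function $\alpha_\fp$, bounded by $1$ and equal to $U_\fp$ times a unit of $\Lambda$, with these properties.
\begin{itemize}
\item $U_p$ is $\prod_\fp\alpha_\fp^{e_\fp}$ times a unit of $\Lambda$, where $e_\fp$ is the ramification index.
\item For every $z\in\CE$, the $(\varphi,\Gamma)$-module of $\rho_z|_{G_{F_\fp}}\otimes\nu_\fp^{-1}$ has a non-zero invariant vector with $\varphi^{f_\fp}=\alpha_\fp(z)$, where $f_\fp$ is the residue degree.
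\item Its Sen weights at an embedding $\tau$ are $0$ and $1-\wt_\tau(\kappa_\fp)$.
\end{itemize}

Let $\widetilde\CE$ be the normalization of the Zariski closure of $\CE$ in $\CE^\ad$. A Fredholm hypersurface is flat over its base, so $\CZ$ is Zariski dense in $\CZ^\ad$, and $\widetilde\CE\to\CZ^\ad$ is finite and surjective. By Riemann extension, the trace, the determinant and the $\alpha_\fp$ extend to $\widetilde\CE$. The $\alpha_\fp$ are units because $U_p$ is. The trace and determinant remain continuous, since on an affinoid of $\widetilde\CE$ the valuation $v$ is computed on the rigid subdomain $\{v(p)\leq m\}$ for large $m$.

Let $\chi$ be the cyclotomic character. At classical points, $\det\rho_z\cdot\chi^{-1}\cdot(w\circ\chi)$ is a ray class character modulo $N\infty$. By density it is killed on all of $\widetilde\CE$ by the order of the ray class group. So it is trivial on $G_{K_\fp}$ for every sufficiently large finite extension $K_\fp/F_\fp$. Enlarging $E$ and the $K_\fp$, we may assume that each $K_\fp$ satisfies the conventions of Section~\ref{sec:periods}. Put
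\[
\delta_\fp=\chi\cdot(w\circ\chi)^{-1}\nu_\fp^{-2}\colon G_{K_\fp}\to\Lambda^\times,\qquad\alpha'_\fp=\alpha_\fp^{[\BF:\BF_p]/f_\fp}.
\]
On inertia $\delta_\fp=\chi\kappa_\fp^{-1}$. Hence $\delta_\fp$ has infinite image on inertia at every non-degenerate point of characteristic $p$.

\begin{proposition}\label{prop:galois}
Let $\Spa A\to\widetilde\CE$ be a morphism from a connected curve, with $p\in A^\times$ if $p=2$. After replacing $\Spa A$ by a finite cover by a connected curve, there is for each $\fp$ a rank two representation $V_\fp$ of $G_{K_\fp}$ over $A$ with determinant $\delta_\fp$, having an $\alpha'_\fp(y)$-period at every point $y$. At points of characteristic zero its Sen weights are $0$ and the $1-\wt_\tau(\kappa_\fp)$.
\end{proposition}

\begin{proof}
By \cite[Theorem~2.12]{Che}, the trace and determinant come from a semisimple representation $\rho$ of $G_F$ over an algebraic closure of the fraction field of $A$. We may replace $A$ by its normalization in any finite extension.

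If $\rho$ is irreducible, choose $\sigma_1,\dots,\sigma_4$ whose images span the matrix algebra; we may assume that these images have entries in the fraction field. Then $\Delta=\det(\tr(\sigma_i\sigma_j))$ is non-zero, and $\Delta\rho(\sigma)=\sum a_i(\sigma)\rho(\sigma_i)$ with continuous $a_i\colon G_F\to A$. So $\rho$ stabilizes a finite projective $A$-lattice $V$. The action is continuous by the open mapping theorem, and $V_y$ is irreducible when $\Delta(y)\neq0$.

If $\rho=\chi_1\oplus\chi_2$, then either $\tr=2\chi_1$, or for some $\sigma_0$
\[
\chi_1(\sigma)=\frac{\tr(\sigma\sigma_0)-\chi_2(\sigma_0)\tr(\sigma)}{\chi_1(\sigma_0)-\chi_2(\sigma_0)}.
\]
The values of the $\chi_i$ are integral over $A$, so after a finite extension the $\chi_i$ are continuous and $A$-valued. Let $V$ be their sum.

In both cases $V_y$ is semisimple for almost all $y$. Put $V_\fp=V|_{G_{K_\fp}}\otimes\nu_\fp^{-1}$. Only the periods need discussion. If $p\neq0$ in $A$, they exist at almost all points by the results recalled above, hence everywhere by Proposition~\ref{prop:periods}. Every point $z\in\widetilde\CE$ lies on such a curve, and the existence of a period passes to the semisimplification by left exactness. So $\rho_z\otimes\nu_\fp^{-1}$ has a period for every $z\in\widetilde\CE$. The same argument now applies when $p=0$ in $A$.
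\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proposition}\label{prop:key}
Let $Y$ be a connected curve as in Theorem~\ref{thm:main}, and let $\Phi$ be a factor of $P$ over $Y$. If $\Phi_0=1$ for some point $0\in Y$, then $\Phi=1$.
\end{proposition}

\begin{proof}
We may shrink $Y$ around $0$. We may also enlarge $E$, by an unramified extension if $0$ has characteristic $p$, adjusting the $K_\fp$ by unramified extensions. So we may assume that $Y=\Spa R$ and each $\delta_\fp$ are as in Section~\ref{sec:setup}, and that $p$ is zero in $R$, is invertible, or vanishes only at $0$. Suppose that $\Phi=\sum c_lT^l\neq1$, and put
\[
\Theta(M)=\sup\{v_z(x):z\in V(\Phi)\text{ has slope at most }M\}.
\]

\emph{Step 1: for large $M$ we have $cM\leq\Theta(M)\leq CM^a$, with $c>0$.} At a zero $z$ of slope at most $M$, some $l\geq1$ satisfies $v_z(c_l)\leq lM$. Since $x$ divides $c_l$, we have $v_z(c_l)\geq v_z(x)+v(c_l)-C$. Lemma~\ref{lem:growth} gives the upper bound.

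For the lower bound, fix $l\geq1$ with $c_l\neq0$. For every large integer $t$ there is a point $y$ with $v_y(x)=t$, by Lemma~\ref{lem:max}. As $c_l$ is a power of $x$ times a unit near $0$, we have $v_y(c_l)\leq Ct$. So $\Phi_y$ has a zero of slope at most $Ct$.

\emph{Step 2: a cut-off function.} On $\widetilde\CE$ the slope is a fixed positive linear combination of the non-negative numbers $h_\fp=v_y(\alpha'_\fp)$. Hence there is an integer $D\geq2$ such that, at any point of slope $M'$, some $\fp$ satisfies
\begin{equation}\label{eq:D}
h_\fp\geq M'/D\quad\text{and}\quad I(h_\fp)\subset[M'/D,DM'].
\end{equation}
Put $D_1=D^{6g}$. Let $M$ be a large integer, and let $n$ be minimal with $p^n>DD_1M$. Choose a zero $z_0$ of slope at most $M$ with $t_0:=v_{z_0}(x)\geq\Theta(M)-1$. By Step~1, $t_0\geq8n$.

The part of $V(\Phi)$ where $v(x)\geq4n$ and the slope is at most $D_1M$ is an affinoid of pure dimension one. Since $\widetilde\CE\to\CZ^\ad$ is finite and surjective, there is a connected curve $\Spa A$, finite over this affinoid, with a compatible map to $\widetilde\CE$ and a point $y_0$ above $z_0$. As $\Phi_0=1$, the function $x$ is a unit in $A$. After a further finite cover, Proposition~\ref{prop:galois} provides the $V_\fp$.

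One of the three cases of Proposition~\ref{prop:periods} applies to each $V_\fp$. This is clear unless $p$ vanishes only at $0$. In that case $p\in A^\times$, and by Lemma~\ref{lem:sen} each $\wt_\tau(\kappa_\fp)$ is non-constant on the connected curve $Y\setminus\{0\}$. So it takes integer values at only countably many points of $\Spa A$, and case (3) applies.

Proposition~\ref{prop:cutoff} now gives functions $f_\fp$ and at most $2g$ exceptional integers in all. The intervals $[M'/D,DM']$ for $M'=D^{3i}M$, $0\leq i\leq2g$, are disjoint. Fix an $M'$ whose interval contains no exceptional integer. Put $f=\prod_\fp f_\fp$ and $\psi(y)=v_y(f)-v_{y_0}(f)$. By \eqref{eq:D}, for large $M$,
\begin{equation}\label{eq:psi}
\psi(y)\geq-5gn\ \text{ for all }y,\qquad\psi(y)\geq\frac{M}{4D}\ \text{ if $y$ has slope }M'.
\end{equation}

\emph{Step 3: the maximum principle.} Write $\lambda=t_0/(20gn)=a_1/a_2$ with positive integers $a_1,a_2$. Apply Lemma~\ref{lem:max} to $f^{a_1}x^{-a_2}$ on the part of $\Spa A$ of slope at most $M'$. This part contains $y_0$ and is finite over $R_{4n}\langle u^{M'}T\rangle$. We obtain a point $y_1$ with
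\[
v_{y_1}(x)\geq t_0+\lambda\psi(y_1),
\]
such that either $v_{y_1}(x)=4n$ or $y_1$ has slope $M'$. The first inequality in \eqref{eq:psi} gives $v_{y_1}(x)\geq3t_0/4>4n$. So $y_1$ has slope $M'$, and the second gives
\[
\Theta(D_1M)\geq v_{y_1}(x)\geq(\Theta(M)-1)\,\frac{M}{80gDn}.
\]
Since $n=O(\log M)$, the ratio $\Theta(D_1M)/\Theta(M)$ tends to infinity. This contradicts Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (2), and may assume that $Y$ is reduced. Suppose that $\deg\Phi_{y_0}=d<\infty$. Pull $\Phi=\sum c_lT^l$ back to a connected curve with a point $0$ above $y_0$, and choose $M$ larger than all slopes of $\Phi_0$. On a small neighbourhood of $0$, the coefficient $c_d$ is a unit and $c_dT^d$ is the strictly dominant term for $v(T)=-M$. Weierstrass factorization gives $\Phi=\Phi_1\Phi_2$ there, with $\Phi_1$ a polynomial of degree $d$ and $\Phi_2$ a Fredholm series equal to $1$ at $0$. By Proposition~\ref{prop:key}, $\Phi_2=1$.

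So for $l>d$ the coefficient $c_l$ vanishes on every connected curve through $y_0$, hence on every irreducible component of $Y$ through $y_0$. At any other point $y$ of such a component we get $\deg\Phi_y\leq d$, and equality follows by exchanging $y$ and $y_0$. Thus the degree is constant on each irreducible component, and so on $Y$.

For (1), the pullback $\alpha$ of $U_p$ is bounded by $1$ on $Y\setminus S$, so it extends to $Y$. By density $P(1/\alpha)=0$ wherever $\alpha\neq0$. Hence $1-\alpha T$ is a factor of $P$ over $Y$. By (2) it has degree one everywhere, so $\alpha$ is a unit and defines a morphism $Y\to\CZ^\ad$. The pullback of $\CE^\ad$ is finite over $Y$ and has a section over $Y\setminus S$. Locally on $Y$ the coordinates of this section are integral over $\CO_Y$, hence bounded, and Riemann extension extends the section.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comp}]
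An irreducible component of $\CE$ is finite and surjective over an irreducible component of $\CZ$. By \cite{CM,Con} the latter is $V(\Phi)$ for a Fredholm series $\Phi$ dividing $P$ over some $\CW_1$. Its degree is positive and, by Theorem~\ref{thm:main}(2), constant. If it is infinite, every $\Phi_y$ has infinitely many zeros. If it is finite, the leading coefficient is a unit on $\CW_1$, and $V(\Phi)$ is finite over $\CW_1$.

All slopes are non-negative, so $\Phi$ and $P/\Phi$ have coefficients in $\Lambda_1=\CO^+(\CW_1)$, a power series ring in $g+1$ variables over a finite extension of $\CO$. The bound on the polydisc $U$ in the proof of Lemma~\ref{lem:growth} passes to both. So they are Fredholm series on the analytic locus of $\Spa\Lambda_1$. The non-degenerate part of this locus is connected, and for odd $p$ the degree is constant on it. The statement about closures follows, because $V(\Phi)$ is flat over the base and is thus the closure of its characteristic zero part.

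Finally, if the degree is finite, the leading coefficient vanishes only at degenerate points. These form a subset of codimension at least two. So the leading coefficient is a unit of $\Lambda_1$, and all slopes are zero.
\end{proof}

\section{Degenerate weights}\label{sec:sharp}

We prove Theorem~\ref{thm:sharp} by exchanging the two refinements at $\fp$, as in Mazur's infinite fern, in a family on which $\kappa_\fp$ is constant.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\kappa_\fp$ have finite order at $w_0$. The residual character of $w_0$ is the reduction of cohomological weights with all $k_\tau=2\nu_\tau+w$ arbitrarily large, and cusp forms exist in such weights by the dimension formula. Deforming one of them with constant slope and using \cite[Proposition~6.8]{Zhu}, we find a point $z\in\CE$ of cohomological weight $(\nu^0,w^0)$ with this residual character, such that all $k^0_\tau$ are as large as we like compared with $h=v_p(U_p(z))$.

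Let $\CW'$ be the analytic locus of the character space of $\bigl(\BZ_p^\times\times\prod_{\fq\neq\fp}\CO_{F_\fq}^\times\bigr)/\mathrm{torsion}$. Map it to $\CW^\ad$ by
\[
(\omega,\nu')\longmapsto\bigl(\nu^0\cdot(\omega\circ\Norm_{F_\fp/\BQ_p})^{-1}\cdot\nu',\ w^0\omega^2\bigr).
\]
On $\CW'$ the character $\kappa_\fp$ is constant. In characteristic $p$, principal units have no torsion and have square roots in a finite extension. It follows that $w_0$ lifts to a point $w_0'\in\CW'$.

Let $\Phi$ be an irreducible factor of $P$ on the generic fibre of $\CW'$ which vanishes at the image of $z$. As in the preceding proof, it extends to $\CW'$. If $\Phi_{w_0'}=1$, take a curve through $w_0'$ on which $p\neq0$ and $\Phi\neq1$; then (2) fails on it. So assume $\Phi_{w_0'}\neq1$. Let $\CE'$ be a reduced irreducible component of $\widetilde\CE\times_{\CW^\ad}\CW'$ which maps onto $V(\Phi)$. It has a point above $w_0'$.

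Consider the algebraic points of $\CW'$ where $\omega$ has exponent $j\geq0$ and the exponents of $\nu'$ lie in $[-j,0]$. They are Zariski dense in every small polydisc around the trivial character, and they give cohomological weights with $k_\tau\geq k_\tau^0$. So the points of $\CE'$ above them with $v_p(U_p)=h$ are Zariski dense. These points are classical by \cite[Corollary~6.7]{Zhu}. They are not Steinberg at $\fp$, since that would force $2e_\fp v_p(\alpha_\fp)=\sum_\tau(k^0_\tau-2)$, the sum being over the embeddings of $F_\fp$. Hence each has a second refinement at $\fp$. Passing to it multiplies $U_\fp$ by
\[
c\,\epsilon\,\alpha_\fp^{-2},\qquad c=\prod_\tau\tau(x_\fp)^{k^0_\tau-1},
\]
and keeps the tame operators and the other $U_\fq$. Here the unit $\epsilon$ is the value of $\det\rho\cdot\nu_\fp^{-2}$ at $x_\fp$, so that $c\epsilon$ is the determinant of crystalline Frobenius.

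The modified eigensystem defines a morphism from the generic fibre $\CE'_\eta$ to $\CE$. Indeed, by density it defines a morphism to $\CZ$. The locus in $\CE'_\eta\times_\CZ\CE$ where the two eigensystems agree maps to $\CE'_\eta$ by a closed immersion with dense image, hence isomorphically.

Choose a curve $Y\to\CE'$ on which $p$ vanishes only at a point $0$ above $w_0'$. We get a morphism $Y\setminus\{0\}\to\CE$ along which $U_p$ pulls back to $\alpha=c^{e_\fp}\cdot(\text{a unit on }Y)$. Since $c$ lies in the maximal ideal of $\CO$, we have $\alpha(0)=0$. So (1) fails, and (2) fails for $1-\alpha T$.

If $z$ is ordinary, then $\Phi$ is a polynomial with unit leading coefficient, by Weierstrass factorization and irreducibility. We are then in the case $\Phi_{w_0'}\neq1$. Ordinary cusp forms of any prescribed large cohomological weight, with level prime to $p$, are obtained by inducing Hecke characters from a CM quadratic extension of $F$ split at all primes above $p$. There are finitely many residual characters, so it suffices that $N$ be divisible by the levels of finitely many such forms.
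\end{proof}

\appendix
\section{A maximum principle}

\begin{lemma}\label{lem:max}
Let $\Spa R$ be a curve, let $x\in R$ vanish only at the point $0$, and let $R_t$ be the ring of $\{v(x)\geq t\}$. The following holds for all large integers $t$. If $\Spa A$ is a non-empty curve finite over $R_t\langle z\rangle$ and $f\in A$ is non-zero, then $\min_yv_y(f)$ is attained at a point with $v_y(x)=t$ or $v_y(z)=0$. In particular, $\Spa R$ has a point with $v_y(x)=t$.
\end{lemma}

\begin{proof}
Let $R_0\ni u$ be a noetherian ring of definition, and let $J\subset R_0$ be the ideal of $0$. Then $R_0/(J,u)$ has dimension zero, and $J$ is topologically nilpotent in $R_t$ for large $t$.

Replacing $f$ by $f^au^b$, we may assume that $v(f)=0$. Choose a ring of definition $A_0\ni f$ which is finite over $R_0\langle x/u^t,z\rangle$. The rational subset $U=\{v(f)=0\}$ is non-empty. Suppose the assertion fails. Then $J$, $x/u^t$ and $z$ are topologically nilpotent on $U$. Hence the ring of definition $A_0\langle1/f\rangle$ of $\CO(U)$ has dimension zero modulo $u$. So $\CO(U)$ has dimension zero, which is impossible for a non-empty open subset of a curve.

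For the last assertion take $A=R_t$, $z=0$ and $f=1$.
\end{proof}

\section{Sen weights near the boundary}

\begin{lemma}\label{lem:sen}
Let $Y=\Spa R$ be a curve on which $p$ vanishes only at $0$, with $k(0)=\BF((u))$. Let $\kappa\colon\CO_{F_\fp}^\times\to R^\times$ be a continuous character whose specialization $\kappa_0$ has infinite order. Then, for every $\tau$, the function $\wt_\tau(\kappa)$ is non-constant on $Y\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $U\cong\BZ_p^d$ be an open subgroup of $\CO_{F_\fp}^\times$. The real logarithm to base $p$ of $v_0(\kappa_0(\gamma)-1)$ defines a valuation, possibly with infinite values, on the $\BQ_p$-vector space $U\otimes\BQ_p$. Choose an orthogonal basis $\gamma_1,\dots,\gamma_d\in U$, ordered so that $\kappa_0(\gamma_j)\neq1$ exactly for $j\leq d'$. By hypothesis $d'\geq1$.

For $j\leq d'$ write $\kappa_0(\gamma_j)=1+c_ju^{a_j}+\cdots$ with $c_j\in\BF^\times$. Raising the $\gamma_j$ to suitable $p$-power exponents, we may assume that $a_j/a_{j'}\in p^\BZ$ only if $a_j=a_{j'}$. By orthogonality, the $c_j$ with a common value of $a_j$ are linearly independent over $\BF_p$. Put $T_j=\kappa(\gamma_j)-1$. Then
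\[
\wt_\tau(\kappa)=\sum_jb_j\log(1+T_j),
\]
where the $b_j\in E^\times$ are the images under $\tau$ of the trace-dual basis of $(\log\gamma_j)$.

Choose a positive $t\in\BZ[1/p]$ such that all pairs $(j,k)$, with $j\leq d'$ and $k\in\BZ$, which minimize
\[
t\,(v_p(b_j)-k)+a_jp^k
\]
have the same value of $a_jp^k$. Any $t$ outside a discrete subset of $(0,\infty)$ will do. The minimizing pairs then share their values of $a_j$, $k$ and $v_p(b_j)$. Let $a$ be this value of $a_j$, let $\Sigma$ be the set of their indices $j$, and let $\mu$ be the minimum.

For large $i$, Lemma~\ref{lem:max} gives a point $y$ with $v_y(p)=p^it$, and $y$ tends to $0$ as $i\to\infty$. For $j>d'$ the function $T_j$ vanishes at $0$. So $v_y(T_j)\geq v_y(p)/C$, and $v_y(b_j\log(1+T_j))\geq-Cv_y(p)$. For $j\leq d'$ we have $v_y(T_j-[c_j]u^{a_j})>a_j$. Among the terms $b_jT_j^l/l$ with $j\leq d'$, those of least valuation have $j\in\Sigma$ and $l=p^{i+k}$, and that valuation is $(\mu/t-i)v_y(p)$. Up to smaller terms their sum is
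\[
\pm p^{-i-k}u^{ap^{i+k}}\sum_{j\in\Sigma}b_j[c_j]^{p^{i+k}}.
\]
The Moore determinant of $(c_j)_{j\in\Sigma}$ is non-zero. So among any $|\Sigma|$ consecutive values of $i$ there is one for which this sum has no cancellation. For such large $i$, the $p$-adic valuation of $\wt_\tau(\kappa)(y)$ is $\mu/t-i$, which is unbounded.
\end{proof}

\end{document}
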